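\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\Cr}{\mathcal C}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\title{\Large\textsc{Cardy's Formula and SLE$_6$ for Nienhuis' Integrable O(1) Loop Model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\footnotesize {\bf Abstract:} We consider Nienhuis' integrable loop model on the square lattice at loop weight $n=1$, on the branch predicted to lie in the universality class of percolation. We prove that crossing probabilities converge to Cardy's formula and that interfaces converge to SLE$_6$. This holds on the whole interval of spectral parameters with nonnegative weights, and more generally on every rhombic embedding of $\mathbb Z^2$ with angles in $[\pi/3,2\pi/3]$, under arbitrary boundary conditions. At the two ends of the interval the model is site percolation on the triangular lattice. In between it has a four--spin interaction and is not positively associated.}

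{\footnotesize {\bf Keywords:} Loop O($n$) model, Yang--Baxter weights, Cardy's formula, Schramm--Loewner evolution, Universality.}
\end{quote}

\section{Introduction}
\subsection{Introductory Remarks}

The loop O($n$) model on the square lattice has a family of weights solving the Yang--Baxter equation \cite{BN}, \cite{N}. Besides $n$, the weights depend on a spectral parameter, which corresponds to drawing the faces as rhombi of angle $\theta$. It has long been predicted that, on the two principal branches of solutions, the scaling limit does not depend on $\theta$ and agrees with that of the O($n$) model on the hexagonal lattice. Ikhlef and Cardy \cite{IC} found that the same weights make a parafermionic observable discretely holomorphic. The resulting questions about SLE are discussed in \cite{DS}. On the dense branch at $n=1$, the prediction is Cardy's formula \cite{Cardy} for crossings and SLE$_6$ for interfaces.

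The weights are then nonnegative exactly when $\pi/3\le\theta\le2\pi/3$. At the endpoints the model is critical site percolation on the triangular lattice, where the prediction is the theorem of Smirnov \cite{Smir}; see also \cite{CN}. The other angles enter the exact computations of \cite{FN} and \cite{MKP}, and the companion model with $n=0$ is studied in \cite{G}, \cite{GM}. As far as we know, the scaling limit has not been established at any interior angle, including the square--symmetric value $\theta=\pi/2$. We establish it for all of them, and we allow the angle to vary along rows and columns.

Conformal invariance has been obtained for some other percolation systems. These include a locally correlated family \cite{BCL} and, in recent preprints, bond percolation on the square lattice \cite{OA1} and Voronoi percolation \cite{OA2}. See also \cite{HM} for isoradial random cluster models, and \cite{Feng} for a proposed approach to the high temperature Ising model. All of these have a Harris--FKG inequality, at least for path events. The present model has none, and most of our work goes into doing without it.

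\subsection{Background and the Loop Form of Smirnov's Proof}

We start from the version of Smirnov's argument given by Khristoforov and Smirnov \cite{KhS}. Mark three boundary points $u_1,u_2,u_3$ and a fourth point $z$, and consider loop configurations with two open paths ending at these points. Let $H_j(z)$ be the probability that $z$ is paired with $u_j$, and put $\tau=e^{2\pi i/3}$. On the hexagonal lattice, $H=\sum_j\tau^jH_j$ has vanishing discrete contour integrals. The Russo--Seymour--Welsh (RSW) estimates make it equicontinuous. Its boundary values then force it to converge to the conformal map onto an equilateral triangle.

In Section 3 we show that the contour relation survives, exactly, for Nienhuis' weights on rhombi. Equicontinuity is harder. The usual RSW theory requires positive association, and one can no longer switch colors on one side of a path without changing the weight. We therefore need crossing estimates in rough domains, with arbitrary spins frozen along the boundary.

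These are proved in Section 4, in three steps. First, summing the contour relation over a rectangle, in the spirit of \cite{DS2}, shows that paths advance a macroscopic distance with positive probability. Second, a crude gluing turns this into a subexponential lower bound on connection probabilities. Third, that bound is played against exponential mixing to show that boundary conditions change crossing probabilities by at most a fixed power. The last step counts pivotal regions along an interpolation, as in Kesten's work \cite{Kesten}, and uses local modifications akin to those of \cite{DST}. Section 5 contains the passage to the limit.

\section{The Integrable O(1) Model}
\subsection{Preliminary Discussion}

In Nienhuis' model each face carries one of nine \emph{pictures}, made of disjoint arcs joining midpoints of its sides. Closed loops have weight $n=-2\cos4\lambda$. With spectral parameter $u$, the pictures have the following weights (see e.g.\ \cite{MKP}):
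\[
\begin{array}{ll}
\text{empty:}&\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u),\\
\text{one turn:}&\sin2\lambda\sin(3\lambda-u)\ \text{ or }\ \sin2\lambda\sin u,\\
\text{one straight arc:}&\sin u\sin(3\lambda-u),\\
\text{two turns:}&\sin(2\lambda-u)\sin(3\lambda-u)\ \text{ or }\ \sin u\sin(u-\lambda).
\end{array}
\]
The rhombus angle is $\theta=\pi u/3\lambda$. Our case is $\lambda=\pi/3$. After division by $\sin^2\theta$, the empty and straight pictures have weight $1$ and each single turn has weight $t$. The two turns around the corners of angle $\theta$ have weight $p$, and the other pair has weight $1-p$. Here
\begin{equation}\label{weights}
t=t(\theta)=\frac{\sin(\pi/3)}{\sin\theta},\qquad p=p(\theta)=\frac{\sin(2\pi/3-\theta)}{\sin\theta}.
\end{equation}
Note that $t(\pi-\theta)=t(\theta)$ and $p(\pi-\theta)=1-p(\theta)$.

\subsection{Setup, Definitions and the Spin Model}

\begin{defn}
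Let $(\alpha_k)_{k\in\mathbb Z}$ and $(\beta_l)_{l\in\mathbb Z}$ satisfy $\pi/3\le\beta_l-\alpha_k\le2\pi/3$ for all $k,l$. The associated \emph{rhombic lattice} is $\mathbb Z^2$, embedded so that the horizontal edges of column $k$ are translates of $e^{i\alpha_k}$ and the vertical edges of row $l$ are translates of $e^{i\beta_l}$. The face $f$ in column $k$ and row $l$ has angle $\theta_f=\beta_l-\alpha_k$ and weights $t_f,p_f$ given by (\ref{weights}).
\end{defn}

The $\alpha_k$ lie in an interval of length $\pi/3$, as do the $\beta_l$, and the embedding is uniformly bi--Lipschitz. Rectangles, heights and lattice distances refer to the coordinates of $\mathbb Z^2$, and $\Lambda_r(x)$ is the square of radius $r$ about $x$. Vertices are regarded as complex numbers through the embedding. Constants $c,C,\eta>0$ may change from line to line. They never depend on the lattice or on boundary conditions.

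Give each vertex a spin $\sigma_v=+1$ (black) or $-1$ (white), and put
\[
J_f=-\tfrac12\log t_f\in[0,J_*],\qquad J_*=\tfrac14\log\tfrac43 .
\]
Independently, give each face a diagonal. With probability $p_f$ it is the one that avoids the corners of angle $\theta_f$. Paths are paths of the resulting triangulation, while \emph{lattice paths} use no diagonals. The symbol $\lr$ denotes connection by a black path.

A \emph{system} on a finite set $V$ of vertices is a measure on spins proportional to
\begin{equation}\label{system}
\exp\Big(\sum_fJ'_f\,\sigma_f\Big),\qquad\sigma_f=\prod_{v\in f\cap V}\sigma_v,\qquad|J'_f|\le J_*,
\end{equation}
together with the independent diagonals. Conditioning on some of the spins gives another system.

On a rectangle, take $J'_f=J_f$ for the faces inside it and $J'_f=0$ otherwise. The spins are in bijection with their values on two adjacent sides together with the products $\sigma_f$, and these variables are independent. Hence these measures are consistent. They define a measure $\PP$ on the plane, which is invariant under exchange of colors.

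\begin{remark}
Let $\sigma_1,\dots,\sigma_4$ be the spins of a face. The increasing events $\{\sigma_1=\sigma_2=1\}$ and $\{\sigma_3=1\text{ or }\sigma_4=1\}$ have covariance $-\frac1{16}\tanh J_f$. So $\PP$ is not positively associated once a single angle lies strictly inside the interval.
\end{remark}

\begin{defn}
A \emph{polygon} $D$ is a Jordan domain bounded by lattice edges and diagonals. Its \emph{tiles} are the faces it contains and the half--faces cut out by boundary diagonals. Let $V(D)$ be its set of interior vertices. A face is \emph{exposed} if it has a corner in $V(D)$ and a corner outside $V(D)$. A \emph{boundary condition} $\xi$ assigns a sign $\xi_f$ to each exposed face. We write $\mu_D^\xi$ for the system on $V(D)$ with $J'_f=\xi_fJ_f$ on exposed faces and $J'_f=J_f$ elsewhere.
\end{defn}

Conditioning $\PP$ on everything outside a polygon produces a boundary condition. So does conditioning $\mu^\xi_D$ on everything outside a smaller polygon.

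Mark an even number of boundary edges and \emph{paint} the arcs between them alternately black and white. The painting need not be related to $\xi$. In each triangle showing both colors, join the midpoints of the two bichromatic sides. This draws the \emph{interfaces}. A face shows a single turn exactly when the product of its four colors is $-1$. Thus, if $D$ is a union of faces and $\xi$ is induced by the painting, the interfaces form Nienhuis' loop model with open paths ending at the marked edges.

\subsection{Scaling Limit and Statement of the Main Theorems}

A \emph{quad} is a polygon with four marked edges $u_1,\dots,u_4$ in counterclockwise order. Let $K_j$ be the set of boundary vertices between $u_j$ and $u_{j+1}$. Paint $K_1,K_3$ black and $K_2,K_4$ white, and let $\Cr=\{K_1\lr K_3\}$. This event fails exactly when a white path joins $K_2$ to $K_4$. With two marked edges $a,b$, the interface from $a$ to $b$ is the \emph{exploration path}.

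For $\delta>0$ let $D_\delta$ be a marked polygon in a rhombic lattice scaled by $\delta$. The lattice may depend on $\delta$. We say that $D_\delta$ \emph{converges} to a marked simply connected domain $\Omega$ if the $D_\delta$ are uniformly bounded and converge in the sense of Carath\'eodory. This means that there are conformal maps $\psi_\delta:\DD\to D_\delta$ converging locally uniformly to a conformal map $\psi:\DD\to\Omega$, and that the preimages of the marked edges converge to distinct points of $\partial\DD$. These points define the marked prime ends of $\Omega$.

\begin{thm}\label{cardy}
Let quads $D_\delta$ converge to $(\Omega;u_1,\dots,u_4)$. Let $\Phi$ be the conformal map from $\Omega$ onto the equilateral triangle with vertices $\Phi(u_j)=\tau^j$, $j=1,2,3$. Then, for any boundary conditions $\xi_\delta$,
\[
\lim_{\delta\to0}\mu_{D_\delta}^{\xi_\delta}(\Cr)=\frac{|\Phi(u_4)-\Phi(u_3)|}{|\Phi(u_1)-\Phi(u_3)|}.
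\]
In particular, the same limit holds under $\PP$.
\end{thm}

\begin{thm}\label{sle}
Let $(D_\delta;a_\delta,b_\delta)$ converge to $(\Omega;a,b)$, and let $\gamma_\delta$ be the exploration path under any boundary condition. Then $\psi_\delta^{-1}(\gamma_\delta)$ converges in law to chordal SLE$_6$ in $\DD$, in the uniform metric modulo reparametrization. If $\psi_\delta\to\psi$ uniformly on $\DD$, then $\gamma_\delta$ converges to SLE$_6$ in $(\Omega;a,b)$.
\end{thm}

By Rad\'o's theorem, the last hypothesis holds when $\Omega$ is a Jordan domain and the boundary curves converge uniformly.

The following standard facts are used throughout. They are proved in Appendix 1.

\begin{lemma}\label{mix}
{\rm(Finite energy.)} In any system $\mu$, if $E$ is increasing in the spins and $W\subset V$, then $\mu(E,\ W\text{ black})\ge3^{-|W|}\mu(E)$.

{\rm(Mixing.)} Suppose two systems on $V$ have the same couplings outside a set $\mathcal G$ of faces. Then they can be coupled so that their spins at $v$ differ with probability at most $\rho^{d(v)}$, where $\rho=3\log\frac43<1$. Here $d(v)$ is the least number of steps from $v$ to a corner of a face of $\mathcal G$, each step joining two vertices of $V$ on a common face.
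\end{lemma}

\section{Loops and Cauchy--Riemann Relations}
\subsection{Configurations with Sources}

Fix a quad $D$ and a boundary condition. The law of the interfaces is proportional to a product of tile weights. A face with no corner on $\partial D$ has Nienhuis' weights. In any other face, $t_f$ may be replaced by $1/t_f$. A half--face is empty or contains one arc; its weight is $t_f^{\pm1}$ if an arc ends on its horizontal side, and $1$ otherwise. The signs are determined by $\xi$ and the painting. We keep these weights fixed from now on.

Identify each side of a tile with its midpoint. A choice of pictures has \emph{sources} $S$ if $S$ is the set of sides at which exactly one arc ends. For a side $z\notin\{u_1,u_2,u_3\}$, let $Z(z)$ be the total weight of the configurations with sources $\{u_1,u_2,u_3,z\}$, and let $P_z$ be the corresponding probability measure. Let $Z_j(z)$ be the weight of those in which $z$ is paired with $u_j$. Define
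\[
F(z)=\sum_{j=1}^3\tau^jZ_j(z),\qquad H_j=\frac{Z_j}{Z},\qquad H=\frac FZ .
\]
By planarity,
\begin{equation}\label{bv}
H_j=0\ \text{ on the boundary arc opposite to }u_j,\qquad H_1(u_4)=\mu_D^\xi(\Cr).
\end{equation}

To describe $P_z$ by spins, record in each tile which sides are used, and fix one such record with the given sources. Every other record differs from it, modulo $2$, by the edge boundary of a unique subset of $V(D)$. Declare that subset white. Then $P_z$ becomes a system on $V(D)$ with couplings $\pm J_f$. In a face with no corner on $\partial D$, the sign is negative exactly when the reference record shows a single turn. The diagonals decide between the two double turns. This has two consequences.

\begin{itemize}
\item[(S1)] The source can be moved from $z$ to $z'$ by adding a chain of arcs to the reference record. Off the chain, this changes neither the couplings nor the rule that converts spins into pictures.
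\item[(S2)] Let $D'\subset D$ be a polygon with no source in its interior. Given everything outside $D'$, the arcs inside are the interfaces of some $\mu_{D'}^{\xi'}$ for some painting.
\end{itemize}

\subsection{Statement and Proof of the Relations}

For a side $e$ of a face, let $dz_e$ be its edge vector, oriented counterclockwise.

\begin{lemma}\label{CR}
For every face $f\subset D$ with no corner on $\partial D$,
\begin{equation}\label{eqCR}
\sum_{e\subset\partial f}F(e)\,dz_e=0 .
\end{equation}
If $f$ is at lattice distance $d$ from $\partial D$, then $\big|\sum_{e\subset\partial f}H(e)\,dz_e\big|\le C\rho^d$.
\end{lemma}

\pf Fix the pictures outside $f$. An odd number of outside strands end on $\partial f$. Label the sides $e_1,\dots,e_4$ counterclockwise, and rotate so that their vectors are $1,e^{i\theta},-1,-e^{i\theta}$. Thus $\theta$ is the angle between $e_4$ and $e_1$. By the symmetry of (\ref{weights}), any side may be called $e_1$.

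Suppose one strand arrives, at $e_1$. The partner of $z$ is then the same for all four positions of $z$. The contribution to (\ref{eqCR}) is a multiple of $1+te^{i\theta}-1-te^{i\theta}=0$.

Suppose three strands arrive, at $e_1,e_2,e_3$. Let $h_k$ be the sum of (weight of the picture)$\,\times\,dz_e$ over the choices of $z=e$ and of the picture in $f$ that attach $z$ to the $k$th strand. For $k=1,3$ we may have $z=e_k$ or $z=e_4$, while for $k=2$ only $z=e_2$ is possible. So
\[
h_1=t-pe^{i\theta},\qquad h_2=e^{i\theta},\qquad h_3=-t-(1-p)e^{i\theta},
\]
and $h_1+h_2+h_3=0$. Comparing real and imaginary parts gives
\[
\sin(\pi/3)\,e^{-i\theta}-\sin(2\pi/3-\theta)=\tau^{-1}\sin\theta .
\]
Hence $h_1=\tau^{-1}h_2$, and therefore $h_k=\tau^{k-2}e^{i\theta}$ for all $k$.

If two of the strands are joined outside $f$, then $z$ always has the same partner. Since closed loops have weight $1$, the contribution is a multiple of $\sum h_k=0$. Otherwise, by planarity, the $k$th strand leads to $u_{k+l}$ for some fixed $l$. The contribution is then a multiple of $\sum\tau^kh_k$, which vanishes because $\sum\tau^{2k}=0$. This proves (\ref{eqCR}).

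It remains to compare $Z(z)$ and $Z(z')$ for two sides of $f$. Add the arc from $z$ to $z'$ modulo $2$. If the sides are opposite, no weight changes and $Z(z')=Z(z)$. If they are adjacent, then $Z(z')/Z(z)$ is the $P_z$--expectation of $t_f^{-1}$ when $f$ shows a single turn, and of $t_f$ otherwise.

Choose a reference record which, within distance $d-C$ of $f$, is a straight line leaving $z$ away from $f$. The couplings there are the $J_f$ themselves. By mixing, the expectation is within $C\rho^d$ of
\[
\EE\big[t_f^{\sigma_f}\big]=\frac{t_f\cdot1+t_f^{-1}\cdot t_f}{1+t_f}=1 .
\]
The bound for $H$ follows. \qed

\begin{remark}\label{triangle}
The same proof applies to a triangular tile whose four pictures all have weight $1$. It gives $F(e_1)+\tau F(e_2)+\tau^2F(e_3)=0$, so the three values form an equilateral triangle. This is Lemma 4 of \cite{KhS}.
\end{remark}

\subsection{An Identity for Three Mean Positions}

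For boundary vertices $v,v'$ of a rectangle, let $[v,v']$ be the closed counterclockwise arc between them. Indices are taken modulo $3$.

\begin{lemma}\label{means}
Let $v_1,v_2,v_3$ be distinct boundary vertices of a rectangle $R$, in counterclockwise order. Under $\PP$, let $X_j$ be the first vertex of $[v_{j+1},v_{j+2}]$ that is joined to $[v_{j+2},v_j]$ by a black path in $R$. Put $X_j=v_{j+2}$ if there is none. Then
\[
\Big|\sum_{j=1}^3\tau^j\,\EE X_j\Big|\le C .
\]
\end{lemma}

\pf Join each boundary vertex $v$ to a point at infinity by an extra edge $g_v$. This surrounds $R$ by a ring of triangles, in which all pictures receive weight $1$. The faces of $R$ receive Nienhuis' weights. Define $F$ as before, with $u_j=g_{v_j}$.

Suppose all sources lie on extra edges. Color the outer corner of each triangle, changing color exactly at the sources. Configurations then correspond to arbitrary colorings of $R$, distributed according to $\PP$. In particular their total weight does not depend on the sources, and we normalize it to be $1$. Adding one arc in a triangle shows that also $Z(e)=1$, and hence $|F(e)|\le1$, for every edge $e$ of $\partial R$.

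Let $v$ lie strictly between $v_{j+1}$ and $v_{j+2}$. Then $g_v$ is paired with $u_{j+2}$ exactly when $[v_{j+1},v]\lr[v_{j+2},v_j]$. So
\begin{equation}\label{ghost}
F(g_v)=\tau^{j+1}+(\tau^{j+2}-\tau^{j+1})\,\PP\big(X_j\in[v_{j+1},v]\big).
\end{equation}
Thus $v\mapsto F(g_v)$ has bounded total variation.

The proof of (\ref{eqCR}) used only planarity outside $f$, so it applies to every face of $R$. Summing gives $\sum_{e\subset\partial R}F(e)\,dz_e=0$. If $e=vv'$ has no marked endpoint, Remark \ref{triangle} gives $|F(e)-F(g_v)|=|F(g_{v'})-F(g_v)|$. Hence
\[
\sum_vF(g_v)(v'-v)=O(1),
\]
where $v'$ is the successor of $v$ and the marked vertices are omitted. Insert (\ref{ghost}) and sum by parts. Up to $O(1)$, the arc $[v_{j+1},v_{j+2}]$ contributes
\[
\tau^{j+2}v_{j+2}-\tau^{j+1}v_{j+1}-(\tau^2-\tau)\,\tau^j\,\EE X_j .
\]
The first two terms cancel in the sum over $j$. \qed

\section{Crossings and Boundary Conditions}
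\subsection{A First Lower Bound}

\begin{nota}
Let $R=[0,m]\times[0,L]$ with $L\ge m$. In this subsection all paths lie in $R$. Put $\ell_h=(0,h)$ and define three subsets of $\partial R$:
\begin{itemize}
\item $A_h$ is the bottom side together with the left side up to $\ell_h$;
\item $B_h$ is the top side together with the left side down to $\ell_h$;
\item $T_h$ is the set of all boundary vertices of height at least $h$.
\end{itemize}
Set $A_h=A_0$ for $h<0$. Finally, let $y=\lfloor m/10\rfloor$ and $a=m/(10L)$.
\end{nota}

\begin{lemma}\label{progress}
There is an $m_0\ge10$ such that, for $m\ge m_0$ and $1\le h<L-y$, at least one of the following holds:
\[
(+)\quad\PP(A_h\lr T_{h+y})\ge a,\qquad\qquad(-)\quad\PP(A_{h-y}\lr B_h)\ge a .
\]
\end{lemma}

\pf Suppose both fail. Apply Lemma \ref{means} with $v_1=(m,L)$, $v_2=\ell_h$ and $v_3=(m,0)$. Then $X_3\in B_h$, $X_1\in A_h$, and $X_2$ lies on the right side.

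If $X_3$ is not on the left side within $y$ steps of $\ell_h$, then $A_h\lr T_{h+y}$. If $X_1$ is not, then by duality a white path joins $A_{h-y}$ to $B_h$. By color symmetry, each of these events has probability less than $a$. So $\EE|X_j-\ell_h|\le y+2La\le0.3\,m$ for $j=1,3$. Lemma \ref{means} now gives
\[
|\EE X_2-\ell_h|\le0.6\,m+C .
\]

If $X_2$ has height above $h+y$, a white path joins $A_h$ to $T_{h+y}$. This too has probability less than $a$. Let $\beta=\inf_l\beta_l$ and consider the real linear form $\chi(w)=\operatorname{Im}(e^{i\beta}\bar w)$, which has norm $1$. It is at least $\sqrt3/2$ on rightward steps, nonnegative on downward steps, and at least $-1$ on upward steps. Therefore
\[
\chi(\EE X_2-\ell_h)\ge\tfrac{\sqrt3}2\,m-y-La\ge0.66\,m .
\]
The two bounds are incompatible for large $m$. \qed

\medskip
Next we glue paths by conditioning on an extremal crossing, as in \cite{Russo}, \cite{SW}. For now we accept a polynomial loss.

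\begin{lemma}\label{glue}
Let $m\ge m_0$ and $1\le h<k\le L$. Let $T$ be $T_k$ or $B_k$, and suppose that $\PP(A_h\lr T)\ge a$. Then, with $g=L^{-C}$,
\begin{equation}\label{eqglue}
\PP(A_0\lr T)\ge g\,\PP(A_0\lr B_h).
\end{equation}
\end{lemma}

\pf We may assume that $\PP(A_0\lr T)<a/2$. Let $T^-$ be $T$ with $k-1$ in place of $k$. By finite energy it suffices to bound $\PP(A_0\lr T^-)$.

On $\{A_0\lr B_h\}$, let $\Gamma$ be the black crossing closest to the corner $\ell_0$. Condition on $\Gamma=\gamma$, where we may suppose that $\gamma$ misses $T^-$. Extend $\gamma$ outward by one lattice edge at each end. It then cuts $[-1,m+1]\times[-1,L+1]$ into two polygons. Let $D$ be the one containing $T$, and let $W=R\setminus V(D)$. The event $\{\Gamma=\gamma\}$ depends only on the spins in $W$ and on diagonals of faces not contained in $D$.

Under the unconditioned measure, with probability at least $a/2$ a black path joins $T$ to $A_h\setminus A_0$. Such a path must meet $\gamma$ or cross one of its diagonals. Hence
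\begin{equation}\label{star}
\PP\big(\text{a black path in }V(D)\text{ joins }T\text{ to a neighbor of }\gamma\big)\ge a/2 .
\end{equation}

Let $r=\lceil C\log L\rceil$. By mixing, the conditioning changes the law of the configuration at distance more than $r$ from $W$ by at most $a/4$ in total variation. So either $T$ comes within distance $r+1$ of $W$, or, with conditional probability at least $a/4$, a black path in $V(D)$ from $T$ does. In both cases some fixed vertex $x\in V(D)$ within distance $r+1$ of $W$ is joined to $T$ with conditional probability at least $ca/L^2$.

A shortest lattice path in $R$ from $x$ to $W$ has length at most $2r+2$ and ends on $\gamma$. By finite energy, making it black costs a factor of at least $3^{-2r-2}$. Since $a\ge1/L$, the lemma follows. \qed

\begin{cor}\label{long}
For $L\ge m\ge m_0$, an $m\times L$ rectangle is crossed lengthwise by a black path with $\PP$--probability at least $L^{-CL/m}$.
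\end{cor}

\pf Let $q(h)=\PP(A_0\lr T_h)$, so that $q(1)\ge c$. We claim that
\begin{equation}\label{step}
q(h+y)\ge\tfrac16\,g^2\,q(h)\qquad\text{for }1\le h<L-2y .
\end{equation}
The class of rhombic lattices is closed under reflection, so we may assume that $\PP(A_0\lr B_h)\ge q(h)/2$. If $(+)$ holds at $h$, the claim follows from (\ref{eqglue}).

Suppose that $(+)$ fails at $h$. Then $(-)$ fails at $h+y$, since $B_{h+y}\subset T_{h+y}$. So $(+)$ holds at $h+y$. Let $h'\in(h,h+y]$ be the least height at which $(+)$ holds. Then $(-)$ holds at $h'-1$, whence $\PP(A_h\lr B_{h'-1})\ge a$. Now pass from $B_h$ to $B_{h'-1}$ by (\ref{eqglue}), unless they are equal. Pass from there to $B_{h'}$ by finite energy, and then to $T_{h'+y}\subset T_{h+y}$ by (\ref{eqglue}). This proves (\ref{step}).

Iterate (\ref{step}), with $L+2y$ in place of $L$. Horizontal rectangles are treated by exchanging the coordinates. \qed

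\begin{lemma}\label{cheap}
For each $\varepsilon>0$ there is a $c_\varepsilon>0$ with the following property. Let $Q,Q'$ be rectangles, possibly overlapping, with at most $k$ vertices on a side and with aspect ratio (in vertices) at most $2$. Consider a system on $V\supset Q\cup Q'$ with $J'_f=J_f$ on the faces of $Q$ and of $Q'$. Let $x,w\in Q$ and $x',w'\in Q'$. Given all spins and diagonals outside $Q\cup Q'$, the probability that $x\lr w$ in $Q$ and $x'\lr w'$ in $Q'$ is at least $c_\varepsilon e^{-\varepsilon k}$. The same holds for white.
\end{lemma}

\pf Take $m$ large and $L=\lfloor m^{3/2}\rfloor$. To the edge from $(0,0)$ to $(L,0)$ of the coarse grid $L\mathbb Z^2$, attach the \emph{tube} $[4m,L-4m]\times[0,m]$. Attach tubes to the other coarse edges by translation and exchange of coordinates. The $m$--neighborhoods of the tubes are disjoint.

Suppose that such a neighborhood lies in $Q$ or in $Q'$, and condition on everything outside it. By Corollary \ref{long} and mixing, the tube is crossed lengthwise with probability at least
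\[
L^{-CL/m}-CLm\rho^m\ge e^{-C\sqrt m\log m}.
\]
To join the crossing to both endpoints of the coarse edge, it suffices to make $Cm$ fixed vertices black: the two short sides of the tube and two segments.

We can travel from $x$ to $w$ along lattice paths in $Q$ of total length at most $CL$, together with at most $2k/L$ coarse edges whose tube neighborhoods lie in $Q$. (If a side of $Q$ is shorter than $10L$, no coarse edge is needed.) Do the same in $Q'$. Require all these tubes to be crossed, conditioning on one after another. Then use finite energy for the vertices that must be black. The probability obtained is at least
\[
3^{-CL}\exp\Big(-\frac{4k}L\big(C\sqrt m\log m+Cm\big)\Big).
\]
Now choose $m$ large in terms of $\varepsilon$. \qed

\subsection{Comparison of Boundary Conditions}

\begin{thm}\label{compare}
There is a constant $C$ such that, for every quad $D$ and all boundary conditions $\xi,\xi'$,
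\[
\mu_D^\xi(\Cr)\ge\big(\mu_D^{\xi'}(\Cr)/e\big)^C .
\]
Consequently $\big(\PP(\Cr)/e\big)^C\le\mu_D^\xi(\Cr)\le e\,\PP(\Cr)^{1/C}$.
\end{thm}

The proof needs one lemma. For $0\le s\le1$, let $\mu_s$ be obtained from $\mu^\xi_D$ by multiplying the couplings of the exposed faces by $s$. Note that $\mu_0$ does not depend on $\xi$.

Let $f$ be exposed and $k\ge0$. The \emph{block} $\Lambda_k(f)$ is the square of vertices within distance $k$ of $f$. It always contains a vertex of $\partial D$. Its \emph{variables} are its spins in $V(D)$ and the diagonals of the faces of $D$ with all corners in the block. The block is \emph{pivotal} if the conditional probability of $\Cr$, given all other variables, is neither $0$ nor $1$.

\begin{lemma}\label{pivotal}
For each $\varepsilon>0$ there is a $c_\varepsilon>0$ such that the following holds for all $D,\xi,s$ and $k$. In any family of disjoint blocks $\Lambda_k(f)$, the number $N$ of pivotal blocks satisfies
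\[
\mu_s(N>2n)\le(1-c_\varepsilon e^{-\varepsilon k})^n,\qquad n\ge0 .
\]
\end{lemma}

\pf Reveal all variables outside the blocks. Then proceed in rounds, revealing at most two blocks per round, until $\Cr$ is almost surely decided. A block that is never revealed is not pivotal. So it suffices to arrange that each round decides $\Cr$ with conditional probability at least $c_\varepsilon e^{-\varepsilon k}$.

Let $x\in V(D)$ lie in an unrevealed block $B$. Let $Q(x)$ be the largest set of the form $\Lambda_r(x)\cap B$ that is contained in $V(D)$. It is a rectangle with between $r+1$ and $2r+1$ vertices on each side. Fix a shortest lattice path in $B$ from $Q(x)$ to the complement of $V(D)$. It has at most two steps and ends on one of the arcs $K_j$. Call this $j$ the \emph{label} of $x$.

Complete the configuration tentatively. Give each unrevealed vertex the color of the arc named by its label, and each unrevealed diagonal a value of probability at least $\frac12$. The completion has a black path from $K_1$ to $K_3$ or a white path from $K_2$ to $K_4$. The two cases are alike, so assume the first. We may suppose that only the endpoints of the path lie on $\partial D$, and we label them $1$ and $3$.

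Every unrevealed vertex of this path has label $1$ or $3$. So, among the labeled vertices of the path, two consecutive ones $x,x'$ have labels $1$ and $3$. The piece of path between them either needs no unrevealed variable other than the spins at $x$ and $x'$, or is a single unrevealed diagonal. Reveal the blocks that contain these variables. There are at most two, and there is at least one because $\Cr$ is undecided.

The event $\Cr$ is now decided if the following requirements are met.
\begin{itemize}
\item If $x\in V(D)$, it is joined in black within $Q(x)$ to the short path that defines its label, and that path is black. The same holds for $x'$.
\item If the piece is an unrevealed diagonal and another corner of its face lies in $V(D)$, then one such corner, chosen in advance, is black. If both other corners lie on $\partial D$, the diagonal takes its tentative value.
\end{itemize}
In the last case the face belongs to neither $Q(x)$ nor $Q(x')$, so its diagonal is independent of the first requirement. Lemma \ref{cheap} and finite energy show that all requirements are met with probability at least $c_\varepsilon e^{-\varepsilon k}$. \qed

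\medskip
\noindent{\bf Proof of Theorem \ref{compare}: }Write $q=q(s)=\mu_s(\Cr)$. All the measures have the same null sets, so we may assume $q>0$. We have
\[
q'(s)=\sum_{f\text{ exposed}}\xi_fJ_f\operatorname{Cov}_s(\mathbf 1_\Cr,\sigma_f).
\]

Fix $f$. For $k\ge0$ let $\mathcal F_k$ be generated by the variables outside $\Lambda_k(f)$, and let $\mathcal F_{-1}$ be generated by all variables. Put $M_k=\mu_s(\Cr\mid\mathcal F_k)$. Then $M_{-1}=\mathbf 1_\Cr$ and $M_k=q$ for large $k$, so
\[
\operatorname{Cov}_s(\mathbf 1_\Cr,\sigma_f)=\sum_{k\ge0}\mu_s\Big[(M_{k-1}-M_k)\big(\mu_s[\sigma_f\mid\mathcal F_{k-1}]-\mu_s[\sigma_f]\big)\Big].
\]
By mixing, the second factor is at most $C\rho^k$ in absolute value. For the first factor,
\[
\mu_s|M_{k-1}-M_k|\le\mu_s|\mathbf 1_\Cr-M_k|=2\mu_s[M_k(1-M_k)]\le2\mu_s\big(\Cr,\ \Lambda_k(f)\text{ pivotal}\big).
\]

For fixed $k$, split the exposed faces into at most $(2k+3)^2$ families with disjoint blocks. Put $\pi_k=c_\varepsilon e^{-\varepsilon k}$. In each family, Lemma \ref{pivotal} gives
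\[
\mu_s[N\mathbf 1_\Cr]\le2\sum_{n\ge0}\min\{q,(1-\pi_k)^n\}\le\frac4{\pi_k}\,q\log\frac eq .
\]
Choose $\varepsilon$ with $\rho e^\varepsilon<1$. Then
\[
|q'(s)|\le C\,q\log\frac eq\ \sum_{k\ge0}(2k+3)^2\rho^ke^{\varepsilon k}\le C'\,q\log\frac eq .
\]
Thus $\log\log(e/q(s))$ has bounded derivative on $[0,1]$. Comparing both $\xi$ and $\xi'$ with $s=0$ proves the first assertion. The second follows because $\PP(\Cr)$ is an average of values $\mu_D^{\xi'}(\Cr)$. \qed

\subsection{Critical Crossing Estimates}

The \emph{modulus} of a quad is the extremal distance, within it, between the boundary arcs $(u_1,u_2)$ and $(u_3,u_4)$.

\begin{thm}\label{critical}
The following hold on every rhombic lattice.
\begin{itemize}
\item[\rm(i)] Given everything outside a rectangle, it is crossed lengthwise in black with probability bounded below in terms of its aspect ratio.
\item[\rm(ii)] For $1\le r\le r'$, the $\PP$--probability of a monochromatic path from $\Lambda_r(x)$ to the outside of $\Lambda_{r'}(x)$ is at most $C(r/r')^\eta$.
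\item[\rm(iii)] Every quad of modulus $M$ satisfies $\mu_D^\xi(\Cr)\le CM^{-\eta}$ for all $\xi$. The same holds with the colors exchanged.
\end{itemize}
\end{thm}

\pf (i) Return to the proof of Lemma \ref{glue}. Make $D$ a quad by letting $K_1$ be the extended path $\gamma$. Let $K_3$ be the arc of the enlarged rectangle that faces $T$, ending at height $k$. By (\ref{star}), $\PP(\Cr)\ge a/2$. By Theorem \ref{compare}, $\Cr$ has probability at least $(a/2e)^C$ given $\Gamma=\gamma$. On $\Cr$, the path $\gamma$ is joined to $T^-$ in $R$.

Hence (\ref{eqglue}) holds with $g=c\,a^C$, which depends only on $L/m$. Iterating (\ref{step}) proves (i) under $\PP$; rectangles with $m<m_0$ are covered by finite energy. For the conditional statement, apply Theorem \ref{compare} to the rectangle enlarged by one layer.

(ii) Let $n\ge2$ and condition on everything outside $\Lambda_{3n}\setminus\Lambda_n$. By (i), with probability at least $c$ both $[-3n,-2n]\times[-3n,3n]$ and its mirror image are crossed vertically in black. Condition on the leftmost crossing of the first and the rightmost crossing of the second.

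From the part of $\Lambda_{3n}$ between the two crossings, remove $\Lambda_n$. Remove also the segments of the horizontal axis that run from $\Lambda_n$ to their first contact with each crossing. Two unexplored polygons remain. In each, let $K_1,K_3$ be the portions of the two crossings.

A black horizontal crossing of $[-3n,3n]\times[2n,3n-1]$ forces $\Cr$ in the upper polygon. So $\PP(\Cr)\ge c$ there, and likewise in the lower one. By Theorem \ref{compare}, applied to each in turn, both are crossed with conditional probability at least $c$. Then a black circuit surrounds $\Lambda_n$. Use this in disjoint annuli, and for both colors.

(iii) Let $r$ be the infimum of the lengths of curves in $D$ joining the arcs $(u_2,u_3)$ and $(u_4,u_1)$. These arcs are disjoint unions of half--edges, so $r\ge c$. Every crossing meets one fixed curve of length at most $2r$. By Lemma \ref{area} in Appendix 2, for large $M$ every crossing has diameter at least $cr\sqrt M$. So (ii) gives $\PP(\Cr)\le CM^{-\eta}$. Now apply Theorem \ref{compare}. \qed

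\section{Convergence to the Continuum}
\subsection{Equicontinuity}

We work in the setting of Theorem \ref{cardy}, and regard $H$ as a function on $\overline\DD$ through $\psi_\delta$. By Beurling's estimate, a connected subset of $D_\delta$ of diameter $d$ has a preimage of diameter $O(\sqrt d)$. In particular the preimages of tiles are uniformly small.

\begin{lemma}\label{equi}
We have
\[
\lim_{\varepsilon\to0}\ \limsup_{\delta\to0}\ \sup\big\{|H(z)-H(z')|:\ |\psi_\delta^{-1}(z)-\psi_\delta^{-1}(z')|\le\varepsilon\big\}=0 .
\]
\end{lemma}

\pf Put $\zeta=\psi_\delta^{-1}(z)$. We first enclose $z$ and $z'$ in a small region $Y$. If $|\zeta|<1-\sqrt\varepsilon$, let $Y$ be bounded by a lattice circuit that follows the image of the circle of radius $2\varepsilon$ about $\zeta$. Otherwise let $Y$ be cut off by a lattice crosscut that follows the image of the circle of radius $3\sqrt\varepsilon$ about $\zeta/|\zeta|$.

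For small $\delta$, a chain of tiles joins $z$ to $z'$ and stays at least $c(\varepsilon)/\delta$ steps, within $D_\delta$, from $D_\delta\setminus Y$. There are $O(\delta^{-2})$ vertices in all. By (S1) and mixing, $P_z$ and $P_{z'}$ can be coupled to agree outside $Y$ with probability $1-o(1)$.

Follow the strands from $u_1,u_2,u_3$ until they enter $Y$. If two of them join outside $Y$, the third marked point is the partner of both $z$ and $z'$. So it suffices to bound the $P_z$--probability that all three strands enter $Y$.

The preimage of $Y$ has diameter $O(\sqrt\varepsilon)$. Hence its distance from one of the three arcs between the marked points is bounded below. Say this is the arc $I$ from $u_2$ to $u_3$. Reveal the strand from $u_1$, triangle by triangle, until it enters $Y$. If a visited triangle touches $I$, one of the other two strands is cut off from $Y$.

Otherwise remove $Y$ and the visited triangles, and let $D'$ be the remaining component adjacent to $I$. The removed set is connected through edges to the exterior, so $D'$ is a polygon. If it borders $Y$, it does so along a single arc $I'$. By monotonicity of extremal length, the extremal distance between $I$ and $I'$ in $D'$ is at least $c\log(1/\varepsilon)$.

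Suppose that the strands from $u_2$ and $u_3$ both reach $I'$. Every vertex between them is interior to $D'$ or lies on $I\cup I'$. Those that line the strand from $u_2$ contain a monochromatic path from $I$ to $I'$ through interior vertices. By (S2) and Theorem \ref{critical}(iii), this has conditional probability at most $C(\log(1/\varepsilon))^{-\eta}$. \qed

\subsection{Contour Integration and Proof of Theorem \ref{cardy}}

By Lemma \ref{equi}, along a subsequence $H$ converges uniformly to a continuous function $h$ on $\overline\DD$. Approximate a rectangular contour in $\Omega$ by lattice contours of bounded length, and sum the second assertion of Lemma \ref{CR} over the enclosed faces. The total error is $O(\delta^{-2}\rho^{c/\delta})$. So the contour integral of $h\circ\psi^{-1}$ vanishes, and $h$ is holomorphic by Morera's theorem.

We finish as in \cite{KhS}. By (\ref{bv}), $h$ maps the boundary arc opposite to $u_j$ into the segment $[\tau^{j+1},\tau^{j+2}]$. Hence $h(\partial\DD)$ winds once around each interior point of the triangle, and not at all around exterior points. By the argument principle, $h$ is a conformal map onto the triangle. It sends the marked points to the correct vertices, so $h=\Phi\circ\psi$.

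The limit does not depend on the subsequence. Finally, (\ref{bv}) gives
\[
H(u_4)=1+(\tau-1)\,\mu^{\xi_\delta}_{D_\delta}(\Cr),
\]
and the formula follows. \qed

\subsection{Proof of Theorem \ref{sle}}

Reveal the exploration path triangle by triangle. After $n$ steps, the unvisited component that leads to $b$ is a polygon $D^n$. The conditional law inside it is a mixture of measures $\mu_{D^n}^\xi$.

We use the following result of Kemppainen and Smirnov \cite[Theorem 1.5, Corollary 1.7, Proposition 2.6]{KeS}. A topological quadrilateral in the slit domain is \emph{avoidable} if two opposite sides lie on the boundary and it does not separate the tip from $b$. A crossing joins the other two sides. Suppose that for some $M$, given the curve up to any stopping time, each avoidable quadrilateral of modulus at least $M$ is crossed with probability at most $\frac12$. Then the images of the curves in $\DD$ are tight, every subsequential limit is a Loewner curve, and the driving functions converge along with the curves. The hypothesis is verified in Lemma \ref{unforced} of Appendix 2.

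The limit is identified by the usual martingale argument \cite{Smir2}. Map to the upper half--plane with $a\mapsto0$ and $b\mapsto\infty$, the positive axis being black. Let $W_s$ and $g_s$ be the driving function and Loewner maps of a subsequential limit. Stop when $\max\{s,|W_s|\}$ reaches $N$. For all but countably many $N$, this time is almost surely continuous in the driving function. The stopped hulls lie in a fixed bounded set.

Take $x$ large. Let $u_1=a$ and $u_2=b$, and let $u_3,u_4$ be boundary edges whose images tend to $-2x$ and $-x$. The conditional probability of $\Cr$ given the first $n$ steps is a bounded martingale. Before the stopping time it is a crossing probability of $D^n$, with $u_1$ moved to the tip.

Theorem \ref{cardy} allows arbitrary boundary conditions, so by compactness it applies uniformly to these quads. By Beurling's estimate, the harmonic measures of the four arcs in $D^n$ and in the slit domain differ by $o(1)$. In the limit, therefore, the stopped process
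\[
\mathfrak f\left(\frac{g_s(-x)-g_s(-2x)}{W_s-g_s(-2x)}\right),\qquad\mathfrak f(w)=\int_0^w\big(v(1-v)\big)^{-2/3}\,dv,
\]
is a martingale.

Since $g_s(w)=w+2s/w+O(w^{-2})$, the argument of $\mathfrak f$ equals
\[
\frac12-\frac{W_s}{4x}+\frac{W_s^2-6s}{8x^2}+O(x^{-3}),
\]
uniformly up to the stopping time. Moreover $\mathfrak f'(\frac12)\ne0$ and $\mathfrak f''(\frac12)=0$. Letting $x\to\infty$ shows that $W_s$, and then $W_s^2-6s$, are continuous local martingales. By L\'evy's theorem, $W/\sqrt6$ is a standard Brownian motion. So every subsequential limit is SLE$_6$. The last assertion of the theorem follows by applying $\psi_\delta$. \qed

\section{Conclusion}

On the percolation branch of Nienhuis' model, the spectral parameter affects the limiting crossing probabilities and interfaces only through the shape of the rhombi, as predicted. The exact form of the weights entered the proof through Lemma \ref{CR}. That relation supplied both the holomorphicity of the limit and, by way of Lemma \ref{means}, the initial crossing estimate.

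Several things have not been done here.

1. The lattice has the combinatorics of $\mathbb Z^2$. Lemma \ref{CR} is local, but Section 4 uses rectangles and the explicit marginals of $\PP$ on them.

2. We obtain no rate of convergence, and we do not treat the full collection of loops.

3. The argument is specific to this branch at $n=1$. It needs loops to carry no weight, so that the model is a local spin system, and it needs that system to mix exponentially.

\section{Appendix 1: Finite Energy and Mixing}

\noindent{\bf Proof of Lemma \ref{mix}: }Given the other spins, $v$ is black with probability $\frac12(1+\tanh h_v)$, where
\[
h_v=\sum_{f\ni v}J'_f\prod_{w\in f\cap V,\ w\ne v}\sigma_w .
\]
Since $|h_v|\le4J_*=\log\frac43$, this probability is at least $9/25>1/3$. An increasing event is preserved when $v$ is made black. Finite energy follows, one vertex at a time.

Mixing is Dobrushin's argument \cite{Dob}. Flipping $\sigma_w$ changes the above probability by at most $C_{vw}=\sum_{f\ni v,w}|J'_f|$, and $\sum_{w\ne v}C_{vw}\le12J_*=\rho$. Run the heat bath dynamics of the two systems together, with optimally coupled updates, and take a stationary law. Its disagreement probabilities $b_v$ satisfy $b_v\le\sum_{w\ne v}C_{vw}b_w$ whenever $d(v)\ge1$. By induction on $n$, we get $b_v\le\rho^n$ whenever $d(v)\ge n$. \qed

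\section{Appendix 2: Quadrilaterals of Large Modulus}

The first lemma is a standard length--area estimate; compare \cite{KeS}.

\begin{lemma}\label{area}
Suppose two opposite sides of a topological quadrilateral are at extremal distance $M$. Let $r$ be the infimum of the lengths of curves in it that join the other two sides. Then every curve joining the first two sides has diameter at least $(\sqrt{M/\pi}-1)\,r$.
\end{lemma}

\pf Let such a curve have diameter $d$, and take as metric the indicator of its $r$--neighborhood. The area is at most $\pi(d+r)^2$. Each curve joining the other two sides meets the given one, so it has length at least $r$ in this metric. That family has extremal length $1/M$. Hence $1/M\ge r^2/\big(\pi(d+r)^2\big)$. \qed

\begin{lemma}\label{unforced}
For large $M$, given any initial segment of the exploration path, an avoidable quadrilateral $Q$ of modulus at least $M$ is crossed with probability at most $\frac12$.
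\end{lemma}

\pf Work in lattice units. Let $U$ be the slit domain, and let $D^n\subset U$ be the remaining polygon, counting the current triangle as visited. The two sides of $Q$ on $\partial U$ have the same color, say black. Let $r$ be as in Lemma \ref{area}, and join these sides in $Q$ by a curve $\kappa$ of length at most $2r$.

By Lemma \ref{area}, one of the two ends of $Q$ cannot be reached from $\kappa$ within $Q$ without moving a distance $cr\sqrt M$. So every square centered near $\kappa$, with radius between $Cr$ and $cr\sqrt M$, has a boundary arc that is a crosscut of $Q$ between its black sides and separates $\kappa$ from that end.

Suppose $r$ is below a small constant. The path can then meet $\kappa$ only within distance $O(r)$ of the tip or of $b$, since elsewhere it keeps away from $\partial U$. In that case one of the crosscuts would separate the tip from $b$, which is excluded. So we may assume $r\ge c$.

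Choose two such crosscuts $\ell,\ell'$ on lattice squares, with radii well inside the stated range and in ratio at least $c\sqrt M$. Let $U'$ be the part of $Q$ between them. Every white vertex already revealed is joined to the white side of $\partial U$ by a curve of bounded length in $U$. So none of them belongs to $U'$ or to these two crosscuts.

Each point of $\partial D^n$ is joined to $\partial U$ by a segment of bounded length that avoids $D^n$. It follows that at most one component $D'$ of $U'\cap D^n$ joins $\ell$ to $\ell'$. Indeed, a piece of $\partial D^n$ between two such components, halfway across, could not be so joined. For the same reason, the points of $\partial D'$ on $\ell$ and on $\ell'$ lie in two boundary arcs that stay within bounded distance of $\ell$ and $\ell'$. With these arcs, $D'$ is a quad of modulus at least $c\log M$.

If the path crosses $Q$, the white vertices along it give a white crossing of $D'$ between these two arcs, through interior vertices. By Theorem \ref{critical}(iii), this has probability at most $C(\log M)^{-\eta}$. \qed

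\end{document}
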